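\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Heis}{\mathbb H}

\title{The Lagrangian homology of a closed symplectic manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine which homology classes of a closed symplectic manifold contain
Lipschitz Lagrangian cycles. Vanishing of the cap product with the symplectic
class is sufficient up to dimension six, but not in any higher dimension. We
also show that Lagrangian volume minimisers need not be triangulable, already
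for the Plateau problem in $\C^3$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$.
A Lipschitz singular chain in $M$ is \emph{isotropic} if each of its simplices
pulls $\omega$ back to zero almost everywhere, and \emph{Lagrangian} if in
addition it has dimension $n$. The classes of Lagrangian cycles form a subgroup
of $H_n(M;\Z)$, the \emph{Lagrangian homology} of $M$. Schoen--Wolfson
\cite{SW99,SW01} proposed to find canonical representatives of these classes by
minimising volume. For $n=2$ they proved that the Lagrangian homology is
generated by minimising surfaces which are branched immersions away from
finitely many points \cite[Theorem 8.1]{SW01}. For further work on
representatives in dimension four see \cite{BL}, and for existence and partial
regularity in the related Legendrian problem see \cite{Orr}.

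Two problems arise in carrying this programme to higher dimensions. The first
is to say what the Lagrangian homology is. A class $\alpha$ containing an
isotropic cycle satisfies
\begin{equation}\label{eq:cap}
  \alpha\cap[\omega]=0 \quad\text{in } H_*(M;\R).
\end{equation}
For $n=2$ this condition is sufficient \cite{SW99,SW01}. For integral
$[\omega]$ one can pass to a prequantum circle bundle and use Gromov's
flexibility results for horizontal maps \cite{Gro}. To our knowledge, it has not
been decided whether \eqref{eq:cap} is sufficient in general. The second problem
is whether minimisers in higher dimensions still have finite topological
complexity.

\subsection*{Main results.}
Let $W\subset H^2(M;\Q)$ be the smallest subspace such that
$[\omega]\in W\otimes\R$. Choose integral classes $c_1,\dots,c_r$ which form a
basis of $W$, and let
\[
  \pi:P\to M
\]
be the principal $T^r$-bundle with these Chern classes. The following theorem
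solves the first problem.

\begin{thm}\label{thm:criterion}
Let $k\le n$. A class $\alpha\in H_k(M;\Z)$ contains an isotropic cycle if and
only if its image in $H_k(M;\Q)$ lies in $\pi_*H_k(P;\Q)$.
\end{thm}

Thus the Lagrangian homology depends on $\omega$ only through $W$, and a class
is Lagrangian as soon as a non-zero multiple of it is. The next result compares
the criterion with \eqref{eq:cap}.

\begin{thm}\label{thm:cap}
\begin{enumerate}
\item[(i)] Suppose that $k\le 3$, or that $[\omega]$ is a real multiple of a
rational class, or that $M$ is formal (for instance, K\"ahler). Then a class
$\alpha\in H_k(M;\Z)$, $k\le n$, contains an isotropic cycle if and only if it
satisfies \eqref{eq:cap}.
\item[(ii)] There are a closed $8$-manifold $X$, an affine family
$(\omega_\varepsilon)_{\varepsilon\in\R}$ of symplectic forms on $X$, and a
class $\alpha\in H_4(X;\Z)$ with $\alpha\cap[\omega_\varepsilon]=0$ for all
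$\varepsilon$, such that $\alpha$ is Lagrangian for $\omega_\varepsilon$ exactly
when $\varepsilon\in\Q$.
\item[(iii)] For every $n\ge4$, some closed symplectic $2n$-manifold has a class
in $H_n$ which satisfies \eqref{eq:cap} and has no non-zero Lagrangian multiple.
\end{enumerate}
\end{thm}

The second problem has a negative answer. We call an integral current
\emph{triangulable} if it is a finite simplicial chain embedded by a Lipschitz
map; see Definition \ref{def:triang}. For positive numbers $s_1,\dots,s_{n-1}$
consider the oriented isotropic torus
\[
  Y(s_1,\dots,s_{n-1})=\{z\in\C^n \mid \pi|z_j|^2=s_j \text{ for } j<n,\ z_n=0\}.
\]

\begin{thm}\label{thm:wild}
\begin{enumerate}
\item[(i)] Let $n\ge3$ and let $s_1,\dots,s_{n-1}$ be linearly independent over
$\Q$. There are Lagrangian integral currents in $\C^n$ with boundary
$Y(s_1,\dots,s_{n-1})$, and one of them has least mass. None of them is
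triangulable, and the torus bounds no Lagrangian singular chain.
\item[(ii)] For every $n\ge4$, the class constructed for Theorem
\ref{thm:cap}(iii) contains closed Lagrangian integral currents. For any
Riemannian metric, one of them has least mass. None of them is triangulable.
\end{enumerate}
\end{thm}

The non-existence statements apply in particular to piecewise smooth cycles and
to immersed submanifolds. The cycles produced by Theorem \ref{thm:criterion} are
Lipschitz, and we make no claim that they can be smoothed. The closed manifolds
in Theorem \ref{thm:wild}(ii) are not K\"ahler; we do not decide whether
minimisers in closed K\"ahler manifolds are triangulable.

\subsection*{Periods as a discrete group.}
The proofs rest on regarding $\R$ as a discrete vector space over $\Q$. Write
$[\omega]=\sum t_ic_i$. The numbers $t_i$ are linearly independent over $\Q$ by
minimality of $W$. On a \emph{finite} isotropic complex every $c_i$ must
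therefore vanish separately, and this gives secondary obstructions, the first of
which is a triple Massey product. They are all recorded by the homotopy fibre of
$[\omega]:M\to K(\R,2)$. An integral current can circumvent them by using
infinitely many pieces. We construct such currents by realising the steps of the
Euclidean algorithm as Lagrangian cobordisms between tori.

The use of discrete periods comes from Lagrangian cobordism theory. It goes back
to Eliashberg \cite{Eli} and Audin \cite{Aud}. The closest earlier work is that
of Rathel-Fournier \cite{RF}, who uses it to express the cobordism group of
Lagrangian immersions into a general symplectic manifold as a homotopy group of
a Thom spectrum. Cup products of flux classes also obstruct cobordisms in
Sheridan--Smith \cite{SS}. Building horizontal maps one skeleton at a time is
Gromov's method \cite{Gro}, and our analytic input for it is an extension
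theorem of Wenger--Young \cite{WY}.

\subsection*{Organisation of the paper.}
Section \ref{sec:chains} fixes conventions on chains and currents. Section
\ref{sec:fibration} introduces the homotopy fibre and compares it with $P$, and
Section \ref{sec:flex} turns its chains into isotropic ones. Fillings of tori
are studied in Section \ref{sec:tori}, and the manifold $X$ is constructed in
Section \ref{sec:example}. The theorems are deduced in Section \ref{sec:proofs}.
Appendix \ref{app:heis} contains what we need about the Heisenberg group.

\section{Isotropic chains and currents}\label{sec:chains}

\subsection{Chains.}
Homology has integer coefficients unless others are indicated. By a
\emph{complex} we mean a finite $\Delta$-complex. A continuous map $f:K\to M$
from a complex is \emph{isotropic} if on every simplex it is Lipschitz and
satisfies $f^*\omega=0$ almost everywhere. Faces of an isotropic simplex are
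isotropic, by Lemma \ref{lem:lift} applied in Darboux charts.

The simplices of a singular chain, together with their iterated faces, are the
cells of a complex $K$. The chain is the image of a cellular chain on $K$ under
the tautological map $f:K\to M$. If the chain is isotropic then so is $f$, and
\begin{equation}\label{eq:pullback}
  f^*[\omega]=0\in H^2(K;\R),
\end{equation}
since this class is represented by the cochain which assigns to each $2$-cell
its symplectic area.

\subsection{Currents.}
Our reference is \cite{Fed}. In $\C^n$, an integral current is required to have
finite mass and finite boundary mass, but need not have compact support. An
integral $n$-current $T$ is \emph{Lagrangian} if $T(\omega\wedge\psi)=0$ for
every test form $\psi$. Equivalently, almost every approximate tangent plane of
$T$ is Lagrangian. The first formulation shows that the condition is preserved
under weak limits.

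\begin{defn}\label{def:triang}
An integral current is \emph{triangulable} if it equals $f_\#\kappa$, where
$\kappa$ is an integral chain on a finite simplicial complex $K$, and $f$ is an
injective Lipschitz map on $K$ whose differential on each simplex is injective
almost everywhere.
\end{defn}

\begin{lem}\label{lem:triang}
Let $T=f_\#\kappa$ be a triangulable Lagrangian current, and take $K$ to be the
support $|\kappa|$ of $\kappa$. Then $f$ is isotropic, and
$f(|\partial\kappa|)=\operatorname{spt}\partial T$. In particular, if
$\partial T=0$ then the class of $T$ contains a Lagrangian cycle.
\end{lem}

\begin{proof}
Since $f$ is injective, the area formula involves no cancellation. Since its
Jacobian on a $j$-simplex is positive almost everywhere, it maps subsets of
positive measure to sets of positive $j$-dimensional Hausdorff measure. Hence
$\operatorname{spt}f_\#\kappa'=f(|\kappa'|)$ for every simplicial chain
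$\kappa'$. For the same reason, at almost every point of an $n$-simplex the
image of $df$ is a tangent plane of $T$ on which $\omega$ vanishes.
\end{proof}

\section{The period fibration}\label{sec:fibration}

\subsection{Definition.}
In this section $\R$ carries the discrete topology. Let $F$ be the simplicial
set whose $j$-simplices are the pairs $(\sigma,\beta)$, where
$\sigma:\Delta^j\to M$ is smooth and $\beta$ is a real simplicial $1$-cochain on
$\Delta^j$ such that
\[
  \delta\beta(\tau)=\int_\tau\sigma^*\omega
  \qquad\text{for every $2$-face $\tau$ of $\Delta^j$}.
\]
We identify $M$ up to homotopy with its smooth singular simplicial set. The
projection $p:F\to M$ is the pullback, by the area cocycle, of the universal
fibration
\[
  \delta:C^1(\Delta^\bullet;\R)\to Z^2(\Delta^\bullet;\R)=K(\R,2).
\]
It is thus the principal $K(\R,1)$-fibration classified by $[\omega]$, and a map
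$f:K\to M$ lifts to $F$ if and only if $f^*[\omega]=0$.

A smooth isotropic simplex $\sigma$ has the canonical lift $(\sigma,0)$. We
write $\widetilde Y$ for the resulting lift of a smooth isotropic chain $Y$.

\subsection{Relative homology.}
Let $H_*(M,F)$ be the homology of the mapping cone of $p_*:C_*(F)\to C_*(M)$.
As $\R$ is a torsion-free divisible abelian group,
\[
  H_j(K(\R,1))=\Lambda^j_\Z\R=\Lambda^j_\Q\R \qquad (j\ge1).
\]
We abbreviate this group by $\Lambda^j\R$. The relative Serre spectral sequence
has constant coefficients and takes the form
\begin{equation}\label{eq:ss}
  E^2_{i,j}=H_i(M;\Lambda^j\R)\ \Longrightarrow\ H_{i+j+1}(M,F),
  \qquad i\ge0,\ j\ge1.
\end{equation}
Its edge homomorphism $H_k(M,F)\to E^2_{k-2,1}=H_{k-2}(M;\R)$ is the cap product
with the fibrewise fundamental class in $H^2(M,F;\R)$, and that class restricts
to $[\omega]$ on $M$. So, up to sign, the composition
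\begin{equation}\label{eq:edge}
  H_k(M)\to H_k(M,F)\to H_{k-2}(M;\R)
\end{equation}
sends $\alpha$ to $\alpha\cap[\omega]$.

\subsection{Comparison with the torus bundle.}

\begin{lem}\label{lem:FP}
A class $\alpha\in H_k(M)$ lies in $p_*H_k(F)$ if and only if its rational image
lies in $\pi_*H_k(P;\Q)$.
\end{lem}

\begin{proof}
All terms of \eqref{eq:ss} are vector spaces over $\Q$, so $H_k(M,F)$ is
torsion-free. By exactness of $H_k(F)\to H_k(M)\to H_k(M,F)$, the class $\alpha$
lies in $p_*H_k(F)$ if and only if its rational image lies in $p_*H_k(F;\Q)$.

Split $\R=V\oplus V'$ over $\Q$, where $V=\bigoplus_i\Q t_i$. The class
$[\omega]$ has coefficients in $V$. Hence $F\simeq F_V\times K(V',1)$ over $M$,
where $F_V$ is the principal $K(\Q^r,1)$-fibration classified by
$(c_1,\dots,c_r)$. The inclusion $\Z^r\subset\Q^r$ induces a map $P\to F_V$ over
$M$. It is a rational homology equivalence on fibres, and therefore on total
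spaces. Consequently $F$, $F_V$ and $P$ have the same image in $H_*(M;\Q)$.
\end{proof}

\section{Constructing isotropic maps}\label{sec:flex}

\begin{prop}\label{prop:flex}
Let $K$ be a complex of dimension at most $n$, and let $K_0$ be a subcomplex.
Let $f:K\to M$ be smooth on each simplex and isotropic on $K_0$. If
$[f^*\omega]=0$ in $H^2(K,K_0;\R)$, then $f$ is homotopic relative to $K_0$ to
an isotropic map.
\end{prop}

\begin{proof}
By the simplicial de Rham theorem \cite[Chapter 2]{Dup} there is a piecewise
smooth $1$-form $\eta$ on $K$ with $d\eta=f^*\omega$ and $\eta|_{K_0}=0$. Fix
finitely many bi-Lipschitz Darboux charts on $M$ and a number $\rho>0$ such that
every ball of radius $\rho$ lies in one of them.

Let $K'$ be an iterated barycentric subdivision of $K$ of small mesh $h$.
Parametrise each of its simplices affinely by a standard simplex, and measure
Lipschitz constants in these parametrisations. Then $f$ is $O(h)$-Lipschitz on
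each simplex, and $\int_e\eta=O(h)$ for each edge $e$. All implied constants are
independent of $h$. By induction over the skeleta of $K'$ we construct an
isotropic map $g$ which is $O(\sqrt h)$-Lipschitz on each simplex, and which
agrees with $f$ on the vertices and on $K_0$.

\emph{Edges.} Let $e$ be an oriented edge not contained in $K_0$. Define $g|_e$
to be the path $f|_e$ followed by a round circle in a complex line of a Darboux
chart, enclosing signed area $-\int_e\eta$. This circle has length $O(\sqrt h)$.
For small $h$, the images under $f$ and $g$ of the boundary of a triangle $\tau$
of $K'$ lie in one Darboux ball, together with $f(\tau)$ and the small discs. If
$\lambda$ is a primitive of $\omega$ on that ball, then
\begin{equation}\label{eq:zeroarea}
  \int_{g(\partial\tau)}\lambda=\int_\tau f^*\omega-\int_{\partial\tau}\eta=0.
\end{equation}
This includes triangles with edges in $K_0$, because $\eta$ vanishes there.

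\emph{Higher simplices.} Let $\tau\not\subset K_0$ be a simplex of dimension
$j$, where $2\le j\le n$, and suppose that $g$ has been defined on
$\partial\tau$. Work in a chart containing the $\rho$-ball about the image of a
vertex of $\tau$. By Lemma \ref{lem:lift}, the restriction of $g$ to each face
lifts to the Heisenberg group $\Heis^n$, uniquely up to a vertical translation.
The obstruction to matching these lifts is a class in $H^1(\partial\tau;\R)$. It
vanishes by \eqref{eq:zeroarea} if $j=2$, and the group is zero if $j\ge3$. We
obtain an $O(\sqrt h)$-Lipschitz map $\partial\tau\to\Heis^n$.

Since $j\le n$, Theorem \ref{thm:WY} extends this to an $O(\sqrt h)$-Lipschitz
map $\tau\to\Heis^n$. Its projection to $\R^{2n}$ is isotropic by Lemma
\ref{lem:lift}, and stays inside the chart when $h$ is small. We take it as
$g|_\tau$.

There are at most $n$ stages, so the constants remain independent of $h$. The
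resulting map is Lipschitz and isotropic on the simplices of $K$ as well. Its
uniform distance from $f$ is $O(\sqrt h)$, so short geodesics give the required
homotopy.
\end{proof}

\begin{cor}\label{cor:flex}
Let $k\le n$, and let $B\in C_k(F)$ satisfy $\partial B=\widetilde Y$, where $Y$
is a smooth isotropic cycle, possibly zero. Then there is an isotropic chain
$B'$ with $\partial B'=Y$ such that $B'-p_*B$ is null-homologous in $M$.
\end{cor}

\begin{proof}
Let $K$ be the complex formed by the simplices of $B$ and their faces, and let
$K_0$ be the subcomplex formed in the same way from $\widetilde Y$. The first
components of these simplices define a map $f:K\to M$. Their second components
define a $1$-cochain on $K$ which vanishes on $K_0$ and whose coboundary is the
area cocycle. Hence Proposition \ref{prop:flex} applies. Push the cellular chain
$B$ forward by the isotropic map which it provides.
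\end{proof}

\section{Filling isotropic tori}\label{sec:tori}

On $\C^n$ we use the standard symplectic form and its primitive
$\lambda=\frac12\sum_j|z_j|^2\,d\arg z_j$.

\subsection{Finite fillings.}

\begin{lem}\label{lem:dehn}
Let $Y=Y(s_1,\dots,s_{n-1})$, with the $s_j$ linearly independent over $\Q$.
There is no isotropic map $f:K\to\C^n$ together with an $n$-chain $\kappa$ on $K$
such that $f(|\partial\kappa|)\subset Y$ and $f_*[\partial\kappa]=[Y]$ in
$H_{n-1}(Y)$.
\end{lem}

\begin{proof}
Suppose that they exist. Since $f$ is isotropic, $\ell(e)=\int_ef^*\lambda$ is a
real $1$-cocycle on $K$. On $K_0=|\partial\kappa|$ it represents the pullback of
$[\lambda|_Y]=\sum_js_je_j$, where $e_1,\dots,e_{n-1}$ is the standard basis of
$H^1(Y;\Z)$. Choose $\Q$-linear maps $\phi_j:\R\to\Q$ with
$\phi_j(s_i)=\delta_{ij}$. Then $\ell_j=\phi_j\circ\ell$ is a rational cocycle on
$K$ whose restriction to $K_0$ represents $f^*e_j$. A cocycle vanishes on
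boundaries, so
\[
  0=\langle\ell_1\cup\dots\cup\ell_{n-1},\partial\kappa\rangle
   =\langle e_1\cup\dots\cup e_{n-1},[Y]\rangle=\pm1,
\]
a contradiction.
\end{proof}

\subsection{The Euclidean algorithm.}
The building blocks below are $T^2$-invariant Lagrangians of the kind used by
Harvey--Lawson \cite{HL}.

\begin{lem}\label{lem:euclid}
For $n\ge3$ and arbitrary positive $s_j$, the torus $Y(s_1,\dots,s_{n-1})$
bounds a Lagrangian integral current supported in the ball
$\{\pi|z|^2\le\sum_js_j\}$.
\end{lem}

\begin{proof}
It suffices to treat $n=3$; for larger $n$, take the product with the remaining
circles and permute coordinates. Write $T(u_1,u_2,u_3)$ for the orbit
$\{\pi|z_j|^2=u_j\}$ in $\C^3$.

Let $a\ge b>0$, and write $a=qb+c$ with $q\in\Z_{\ge1}$ and $0\le c<b$. Define
$\Phi:[0,\frac\pi2]\times(\R/2\pi\Z)^2\to\C^3$ by
\[
  \Phi(t,\theta_1,\theta_2)=\frac1{\sqrt\pi}
  \Bigl(\sqrt{c+qb\cos^2t}\;e^{i\theta_1},\
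        \sqrt b\,\cos t\;e^{i\theta_2},\
        \sqrt b\,\sin t\;e^{i(q\theta_1+\theta_2)}\Bigr).
\]
This map is smooth, also when $c=0$, and its image lies in
$\{\pi|z|^2\le a+b\}$. We have
\[
  2\pi\,\Phi^*\lambda
  =(c+qb\cos^2t)\,d\theta_1+b\cos^2t\,d\theta_2
    +b\sin^2t\,(q\,d\theta_1+d\theta_2)
  =a\,d\theta_1+b\,d\theta_2,
\]
so $\Phi^*\omega=0$. At $t=0$ the map is a diffeomorphism onto $T(a,b,0)$. At
$t=\frac\pi2$ it is a diffeomorphism onto $T(c,0,b)$ if $c>0$, and has
one-dimensional image if $c=0$.

Using $a\le2qb$, we find
\[
  \pi|\partial_t\Phi|^2\le2qb,\qquad
  \pi|\partial_{\theta_1}\Phi-q\,\partial_{\theta_2}\Phi|^2\le3q^2b,\qquad
  \pi|\partial_{\theta_2}\Phi|^2=b.
\]
The Jacobian of $\Phi$ is at most the product of the three norms, hence at most
$\sqrt6\,(qb/\pi)^{3/2}$. The current defined by $\Phi$ therefore has mass at
most $Ca^{3/2}$, with $C$ an absolute constant. In particular, $C$ does not
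depend on $q$.

Now run the Euclidean algorithm on $s_1,s_2$. It gives numbers
$u_0\ge u_1>u_2>\cdots$ with $\{u_0,u_1\}=\{s_1,s_2\}$ and $u_{j+2}\le u_j/2$.
Apply the construction to each pair $(u_j,u_{j+1})$ with $u_{j+1}>0$. Permute
the coordinates and choose the orientation at each step so that the initial
torus cancels the final torus of the previous step. The masses are summable, so
the sum $S$ of these currents converges in mass. Hence $S$ is integer
rectifiable and Lagrangian, with support in the stated ball. The final torus of
the $j$-th step has area $4\pi\sqrt{u_{j+1}u_{j+2}}$, which either reaches zero
or tends to zero. Thus $\partial S=Y(s_1,s_2)$.
\end{proof}

\begin{rmk}
The obstruction in Lemma \ref{lem:dehn} is
$s_1\wedge\dots\wedge s_{n-1}\in\Lambda^{n-1}\R$. The two lemmas have a classical
counterpart. A rectangle with incommensurable sides cannot be cut into finitely
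many squares, by Dehn's theorem \cite{Deh}, while the Euclidean algorithm cuts
it into infinitely many.
\end{rmk}

\subsection{Closed currents in dimension eight.}

\begin{prop}\label{prop:currents}
Let $\dim M=8$. Every $\alpha\in H_4(M)$ satisfying \eqref{eq:cap} contains a
closed Lagrangian integral current.
\end{prop}

\begin{proof}
Let $G\subset H_4(M,F)$ be the kernel of the edge homomorphism. By
\eqref{eq:edge}, the image of $\alpha$ lies in $G$. No differential of
\eqref{eq:ss} leaves the columns $i=0,1$. Hence $G$ has a subgroup $G_0$ which is
a quotient of $\Lambda^3\R$, and $G/G_0$ is a quotient of
$H_1(M)\otimes\Lambda^2\R$. We describe generators of $G$, using two kinds of
isotropic $3$-tori $Y$ in open sets $U\subset M$.
\begin{itemize}
\item $U$ is a Darboux ball, and $Y=Y(s_1,s_2,s_3)$.
\item $U$ is a tubular neighbourhood of an embedded loop $\gamma$. The loop is
isotropic and its symplectic normal bundle is trivial. The isotropic
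neighbourhood theorem therefore identifies $U$ with a neighbourhood of
$S^1\times\{0\}$ in $T^*S^1\times\C^3$. We take $Y=S^1\times Y(s_1,s_2)$.
\end{itemize}
In both cases the $s_j$ are arbitrary, sufficiently small, positive numbers. By
Lemma \ref{lem:euclid}, $Y$ bounds a Lagrangian integral current $S_Y$ with
compact support in $U$. Triangulate $Y$ smoothly, and choose a smooth singular
chain $A_Y$ in $U$ with $\partial A_Y=Y$. The pair $(A_Y,\widetilde Y)$ defines a
class $w_Y\in H_4(M,F)$.

The standard primitive $\lambda$ of $\omega$ on $U$ gives a trivialisation
$F|_U\cong U\times K(\R,1)$, under which $(\sigma,\beta)$ corresponds to the
cocycle $\beta-\int\sigma^*\lambda$. The map $Y\to K(\R,1)$ given by the
canonical lift is then classified by $-[\lambda|_Y]$. Its periods are the
numbers $-s_j$, together with zero on the factor $S^1$ in the second case. By
naturality of \eqref{eq:ss} for $U\subset M$, the class $w_Y$ lies in $G$ and is
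represented there by
\[
  \pm s_1\wedge s_2\wedge s_3\in E^2_{0,3},
  \qquad\text{respectively}\qquad
  \pm[\gamma]\otimes(s_1\wedge s_2)\in E^2_{1,2}.
\]
Every interval $(0,\epsilon)$ generates $\R$ as a group, and embedded loops
generate $H_1(M)$. So the classes $w_Y$ generate $G$.

Write the image of $\alpha$ as a finite sum $\sum_jm_jw_{Y_j}$ with $m_j\in\Z$.
By the definition of the mapping cone, there is $B\in C_4(F)$ such that
\[
  \partial B=-\sum_jm_j\widetilde Y_j,
  \qquad
  \Bigl[p_*B+\sum_jm_jA_{Y_j}\Bigr]=\alpha .
\]
Let $B'$ be the isotropic chain given by Corollary \ref{cor:flex}, regarded as a
current. Then $B'+\sum_jm_jS_{Y_j}$ is a closed Lagrangian integral current. It
represents $\alpha$, because each $S_{Y_j}-A_{Y_j}$ is a $4$-cycle in an open set
homotopy equivalent to a point or a circle.
\end{proof}

\section{An eight-dimensional example}\label{sec:example}

We omit wedge signs in this section.

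\subsection{The manifold.}
Denote the coordinate $1$-forms on $T^7=\R^7/\Z^7$ by
$\bar a_0,\dots,\bar a_3,\bar b_0,\bar b_1,\bar b_2$. Let $N$ be the nilpotent
operator on their span given by
\[
  N\bar a_i=\bar a_{i-1},\qquad N\bar b_j=\bar b_{j-1},
  \qquad \bar a_{-1}=\bar b_{-1}=0.
\]
The unipotent matrix $e^{-6N}=1-6N+18N^2-36N^3$ is integral, so it is the action
on constant $1$-forms of an automorphism $\varphi$ of $T^7$. Let $X$ be the
quotient of $\R\times T^7$ by $(x,y)\mapsto(x+6,\varphi(y))$. The forms
\[
  \xi=dx,\qquad a_i=e^{xN}\bar a_i,\qquad b_j=e^{xN}\bar b_j
\]
descend to a coframe on $X$. Extend $N$ to a derivation of the exterior algebra.
Then
\begin{equation}\label{eq:d}
  dw=\xi\,Nw
\end{equation}
for every polynomial $w$ in the $a_i$ and $b_j$ with constant coefficients. Set
\[
  \Omega=\xi a_3+a_0b_2-a_1b_1+a_2b_0,\qquad
  \Gamma=a_0a_1,\qquad
  \omega_\varepsilon=\Omega+\varepsilon\Gamma .
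\]
By \eqref{eq:d}, $\Omega$ and $\Gamma$ are closed. Their periods are rational:
the forms have polynomial coefficients over $\Q$, and $X$ has a triangulation by
rational affine simplices in $[0,6]\times[0,1]^7$. A non-zero monomial of degree
eight contains each of $\xi,b_0,b_1,b_2$, none of which occurs in $\Gamma$. Hence
$\omega_\varepsilon^4=\Omega^4\ne0$, and every $\omega_\varepsilon$ is
symplectic.

\subsection{The homology class.}
Let $L\subset\{0\}\times T^7$ be the coordinate $4$-torus on which $a_2$, $b_1$
and $b_2$ vanish, oriented by $a_0a_1a_3b_0$. Put $\alpha=[L]\in H_4(X)$.

\begin{lem}\label{lem:primitive}
We have $\alpha\cap[\Omega]=\alpha\cap[\Gamma]=0$ in $H_2(X;\R)$.
\end{lem}

\begin{proof}
The first claim holds because $\Omega|_L=0$. For the second, let $\zeta$ be a
closed $2$-form on $X$. Its class restricts on the fibre $\{0\}\times T^7$ to
that of a $\varphi$-invariant constant form $\bar\zeta$, and invariance means
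$N\bar\zeta=0$. Let $z_{ij}$ be the coefficient of $\bar a_i\bar b_j$ in
$\bar\zeta$. The coefficients of $\bar a_0\bar b_2$, $\bar a_1\bar b_1$ and
$\bar a_2\bar b_0$ in $N\bar\zeta$ give
\[
  z_{12}=0,\qquad z_{21}+z_{12}=0,\qquad z_{30}+z_{21}=0.
\]
Therefore $\int_L\Gamma\zeta=z_{30}=0$.
\end{proof}

\subsection{A Massey product.}
Put
\[
  u=a_1b_2-2a_2b_1+3a_3b_0,\qquad v=a_0a_2,\qquad \mu=u\,\Gamma-v\,\Omega .
\]
Equation \eqref{eq:d} gives $du=\xi\Omega$ and $dv=\xi\Gamma$. So $\mu$ is
closed, and up to sign it represents the Massey product
$\langle[\Omega],[\xi],[\Gamma]\rangle$.

\begin{lem}\label{lem:massey}
We have $\int_L\mu=3$. If $\Omega$ and $\Gamma$ both become exact after pullback
by a smooth map to $X$, then so does $\mu$.
\end{lem}

\begin{proof}
On $L$ we have $u=3a_3b_0$ and $v=0$, so $\mu|_L=3a_0a_1a_3b_0$. If
$\Omega=d\vartheta_1$ and $\Gamma=d\vartheta_2$ after pullback, then
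\begin{align*}
  d(u\vartheta_2-v\vartheta_1+\xi\vartheta_1\vartheta_2)
  &=(\xi\Omega\vartheta_2+u\Gamma)-(\xi\Gamma\vartheta_1+v\Omega)
    +(-\xi\Omega\vartheta_2+\xi\Gamma\vartheta_1)\\
  &=\mu. \qedhere
\end{align*}
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:criterion}.}
By Lemma \ref{lem:FP}, we must show that $\alpha$ contains an isotropic cycle if
and only if $\alpha\in p_*H_k(F)$. An isotropic cycle is the image of a cellular
cycle under a map $f:K\to M$ satisfying \eqref{eq:pullback}, and such a map lifts
to $F$. The converse is Corollary \ref{cor:flex} with $Y=0$. \qed

\subsection{Proof of Theorem \ref{thm:cap}.}
(i) Let $I\subset H^*(M;\R)$ be the ideal generated by $c_1,\dots,c_r$, and let
$J\supset I$ be the kernel of $\pi^*$. Since the $t_i$ are independent over $\Q$,
condition \eqref{eq:cap} says that every $\alpha\cap c_i$ vanishes rationally,
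that is, that $\alpha$ annihilates $I$. By Theorem \ref{thm:criterion}, $\alpha$
contains an isotropic cycle if and only if it annihilates $J$. It remains to show
that $I$ and $J$ agree in degree $k$.

If $[\omega]$ is a multiple of a rational class, then $r=1$ and this follows
from the Gysin sequence.

In the other cases, choose closed forms $\gamma_i$ representing the $c_i$. The
real cohomology of $P$ is computed by the Chevalley--Hirsch model
\[
  \Omega^*(M)\otimes\Lambda(\vartheta_1,\dots,\vartheta_r),
  \qquad \deg\vartheta_i=1,\quad d\vartheta_i=\gamma_i,
\]
and $\pi^*$ is induced by the inclusion of $\Omega^*(M)$.

Suppose that $k\le3$. A form $\psi$ representing an element of $J$ of degree $k$
can be written as
\[
  \psi=d\Bigl(\beta+\sum_i\beta_i\vartheta_i
        +\tfrac12\sum_{i,j}\beta_{ij}\vartheta_i\vartheta_j\Bigr),
\]
where the $\beta_{ij}=-\beta_{ji}$ are functions, which are zero if $k<3$. The
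terms quadratic in the $\vartheta_i$ show that the $\beta_{ij}$ are constant. The
linear terms give $d\beta_j+\sum_i\beta_{ij}\gamma_i=0$. As the $c_i$ are
linearly independent, all $\beta_{ij}$ vanish and all $\beta_j$ are closed. Hence
$[\psi]=\pm\sum_i[\beta_i]c_i\in I$.

Finally suppose that $M$ is formal; closed K\"ahler manifolds are formal by
\cite{DGMS}. A quasi-isomorphism of commutative differential graded algebras
remains one after adjoining the $\vartheta_i$, and changing the $\gamma_i$ by
coboundaries gives an isomorphic extension. We may therefore compute $J$ with
$H^*(M;\R)$ in place of $\Omega^*(M)$. The differential then lowers the degree in
the $\vartheta_i$ by exactly one. An exact element which involves no
$\vartheta_i$ is thus the differential of an element linear in the
$\vartheta_i$, and so it lies in $I$.

(ii) Take $X$, $\omega_\varepsilon$ and $\alpha$ from Section \ref{sec:example}.
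Lemma \ref{lem:primitive} gives $\alpha\cap[\omega_\varepsilon]=0$. If
$\varepsilon$ is rational, then $\alpha$ is Lagrangian by (i). If $\varepsilon$
is irrational, then $W$ is spanned by $[\Omega]$ and $[\Gamma]$, so both forms
become exact on $P$. By Lemma \ref{lem:massey}, $\mu$ becomes exact on $P$,
although $\langle[\mu],\alpha\rangle=3$. Theorem \ref{thm:criterion} shows that no
non-zero multiple of $\alpha$ is Lagrangian.

(iii) Let $M=X\times T^{2n-8}$ with the form
$\omega_{\sqrt2}+\sqrt3\,\omega_{\mathrm{std}}$, where $\omega_{\mathrm{std}}$ is
the standard integral form on the torus. Let $L'\subset T^{2n-8}$ be a coordinate
Lagrangian torus, and let $\nu$ be a constant form with $\int_{L'}\nu=1$. For
$n=4$ the second factor is a point. The class $\alpha\times[L']$ satisfies
\eqref{eq:cap}. Since $1,\sqrt2,\sqrt3$ are independent over $\Q$, the space $W$
contains $[\Omega]$ and $[\Gamma]$. Hence $\mu\wedge\nu$ becomes exact on $P$,
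while its integral over $\alpha\times[L']$ is $3$. We conclude as in (ii). \qed

\subsection{Proof of Theorem \ref{thm:wild}.}
In case (i), a Lagrangian integral current with the given boundary exists by
Lemma \ref{lem:euclid}. In case (ii), Proposition \ref{prop:currents} gives a
closed Lagrangian integral current in $\alpha$, and its product with $L'$
represents $\alpha\times[L']$.

In either case, take a sequence of such currents whose masses tend to the
infimum. By the Federer--Fleming compactness theorem \cite[4.2.17]{Fed}, used
locally in the case of $\C^n$, a subsequence converges weakly to an integral
current. The limit is Lagrangian and has the same boundary. In case (ii) it also
has the same homology class \cite[4.4.4]{Fed}. Mass is lower semicontinuous, so
the limit is a minimiser.

In case (i), suppose that $T=f_\#\kappa$ is a triangulable Lagrangian current with
$\partial T=Y$. By Lemma \ref{lem:triang}, $f$ is isotropic and maps
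$|\partial\kappa|$ into $Y$. Integrating a volume form of $Y$ shows that
$f_*[\partial\kappa]=[Y]$, which contradicts Lemma \ref{lem:dehn}. That lemma also
excludes a Lagrangian singular chain whose boundary is a fundamental cycle of
$Y$.

In case (ii), a triangulable Lagrangian representative would make
$\alpha\times[L']$ a Lagrangian class by Lemma \ref{lem:triang}. This contradicts
Theorem \ref{thm:cap}(iii). \qed

\appendix
\section{Lipschitz maps to the Heisenberg group}\label{app:heis}

The Heisenberg group is $\Heis^n=\R^{2n}\times\R$ with contact form $dt-\lambda$.
An absolutely continuous curve is \emph{horizontal} if this form vanishes on it
almost everywhere. The Carnot--Carath\'eodory distance between two points is the
infimum of the Euclidean lengths of the projections to $\R^{2n}$ of horizontal
curves joining them. Curves which are Lipschitz for this distance are horizontal.
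The following lemma is standard.

\begin{lem}\label{lem:lift}
For a Lipschitz map $\sigma:\Delta^j\to\R^{2n}$ the following are equivalent.
\begin{enumerate}
\item[(a)] $\sigma^*\omega=0$ almost everywhere.
\item[(b)] $\int_{\sigma(\partial\tau)}\lambda=0$ for every affine triangle $\tau$
in $\Delta^j$.
\item[(c)] $\sigma$ is the projection of a Lipschitz map $\Delta^j\to\Heis^n$.
\end{enumerate}
The lift in (c) is unique up to vertical translation and has the same Lipschitz
constant as $\sigma$.
\end{lem}

\begin{proof}
The integral of $\lambda$ is continuous under uniform convergence of curves with
uniformly bounded Lipschitz constants. If (a) holds, then the theorems of Fubini
and Stokes give (b) for almost every triangle, and continuity gives it for all of
them. Conversely, rescaling (b) about a point of differentiability gives (a) at
that point.

Given (b), define $t(y)$ by integrating $\lambda$ along the image of the segment
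from a fixed vertex to $y$. Then $(\sigma,t)$ maps every segment to a horizontal
curve. This proves (c) and the claim about Lipschitz constants. Conversely, a
Lipschitz lift maps segments to horizontal curves, which implies both (b) and
uniqueness.
\end{proof}

\begin{thm}[Wenger--Young \cite{WY}]\label{thm:WY}
There is a constant $C_n$ such that, for $1\le j\le n$, every $\ell$-Lipschitz
map $\partial\Delta^j\to\Heis^n$ extends to a $C_n\ell$-Lipschitz map
$\Delta^j\to\Heis^n$.
\end{thm}

This is the case $J^1(\R^n)=\Heis^n$ of their theorem that the jet space Carnot
groups $J^m(\R^n)$ are Lipschitz $(n-1)$-connected.

\end{document}
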